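\documentclass{article}
\usepackage{amsmath,amssymb}
\title{Free Actions of Finite Groups\\on the Standard Contact Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\U}{\mbox{\rm U}}
\newcommand{\Cont}{\mbox{\rm Cont}}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\id}{{\rm id}}
\newcommand{\xst}{\xi_{\rm st}}
\newcommand{\pf}[1]{\vspace{2mm}\noindent{\em #1.}}
\newcommand{\epf}{\hfill $\Box$\vspace{2mm}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\begin{document}
\maketitle

\section{Introduction}
The subject of this paper is the spherical space form problem in contact
geometry: which finite groups act freely by contactomorphisms on a sphere
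$S^{2n-1}$ with its standard contact structure~$\xst$?

The question lies between two classical ones. For primes $p,q$, a finite
group satisfies the {\em $pq$-condition} if all its subgroups of order $pq$
are cyclic. A group acting freely and linearly on a sphere satisfies all
$pq$-conditions~\cite{wolf}. For a free smooth action the $p^2$-conditions
are still necessary, and so, by Milnor~\cite{miln57}, are the
$2p$-conditions. Madsen, Thomas and Wall~\cite{mtw76} proved that these are
sufficient.

Geiges~\cite{geig97} and Geiges and Thomas~\cite{geth98,geth99} constructed
contact structures on non-linear spherical space forms. Since then the
existence of contact structures has been reduced to homotopy
theory~\cite{cpp15,bem15}, and that of Stein fillable ones to bordism
theory~\cite{bcs14}. These results do not say whether the structure induced
on the universal cover can be the standard one. We show that the answer
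differs from both the linear and the smooth one. First, there is a new
condition of Milnor's type.

\begin{thm}
\label{thm:3p}
If a finite group acts freely by contactomorphisms on $(S^{2n-1},\xst)$,
then all its subgroups of order $3p$, with $p$ prime, are cyclic.
\end{thm}

For a prime $q$ dividing $p-1$, write
\[ D_{p,q}=\langle x,y\mid x^p=y^q=1,\ yxy^{-1}=x^r\rangle ,\]
with $r$ of order $q$ mod~$p$, for the non-abelian group of order~$pq$.
It has no free linear action. The second theorem shows that no prime beyond
$2$ and $3$ gives rise to such a family of conditions.

\begin{thm}
\label{thm:pq}
Let $q\geq 5$. If $q$ is $5$ or $7$, assume that $p>8^{q-1}$. Then
$D_{p,q}$ acts freely by contactomorphisms on $(S^{2n-1},\xst)$ for
infinitely many~$n$.
\end{thm}

Thus, with at most finitely many exceptions, $D_{p,q}$ acts freely on a
standard contact sphere if and only if $q\geq 5$. It acts freely and
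smoothly on a sphere if and only if $q\geq 3$. Theorem~\ref{thm:3p} also
excludes the groups ${\rm SL}_2(p)$ with $p\equiv 1$ mod~$3$, and it settles
the problem in dimension five, where the groups $D_{p,3}$ do act freely and
smoothly~\cite{petr71,mads78}.

\begin{cor}
\label{cor:five}
A finite group acts freely by contactomorphisms on $(S^5,\xst)$ if and only
if it is isomorphic to a fixed point free subgroup of~$\U(3)$. The same
holds for $S^{2n-1}$ and $\U(n)$ whenever $n$ is a power of~$3$.
\end{cor}

We do not know whether the $p^2$-, $2p$- and $3p$-conditions are sufficient
in general. Our construction leaves finitely many groups of order $5p$ and
$7p$ undecided, it does not treat groups with a centre, and it produces
spheres of large dimension.

The two theorems are proved independently, along the following lines.
\begin{itemize}
\item The group $D_{p,3}$ is a quotient of the Euclidean triangle group
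$(3,3,3)$. An action therefore defines a flat bundle over a torus with a
symmetry of order three. We encode this bundle in a generating function and
obtain a contradiction from Smith theory and Alexander duality
(Sections 2 and~3).
\item In a suitable linear action of $D_{p,q}$, the fixed points of the $p$
subgroups of order $q$ lie on $p$ coisotropic spheres. The fixed points of
one subgroup can be removed by changing its action near the corresponding
sphere. For the groups in Theorem~\ref{thm:pq} the spheres can be made
disjoint, so that the $p$ changes do not interfere (Sections 4 to~6).
\end{itemize}

Generating functions of the kind used here go back to
Chaperon~\cite{chap84} and, for contactomorphisms of spheres, to
Givental~\cite{give90}; see also~\cite{ther98,sand13}. Smith theory was
applied to their cyclic symmetry by Allais~\cite{alla22}, and Section~3 is
modelled on localization arguments in Floer theory such as
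Seidel's~\cite{seid15}. For restrictions on finite group actions imposed by
a symplectic form on a closed manifold, see~\cite{mund18}. We assume the
basic facts of contact geometry as in~\cite{geig08}. No holomorphic curves
are used.

\section{Conical generating functions}
Let $\Cont$ be the group of coorientation preserving contactomorphisms of
$(S^{2n-1},\xst)$, and $\Cont_0$ its identity component. Every
$\Phi\in\Cont$ lifts to a symplectomorphism of $\R^{2n}\setminus 0$ that
commutes with positive scalars. We denote the lift by the same letter and
put $\Phi(0)=0$. Statements about $C^0$-closeness always refer to the maps
of the sphere. The unit sphere of a Euclidean space $E$ is written~$S(E)$.

A function $F$ on $E$ is {\em conical} if it is of class $C^1$ and
$F(tw)=t^2F(w)$ for $t\geq 0$. It is {\em regular} if, in addition, $0$ is
its only critical point. In that case
\[ L(F)=\{ w\in S(E)\mid F(w)\leq 0\} \]
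is a compact $C^1$-manifold with boundary. Families of conical functions are
understood to be continuous in the $C^1$-topology on $S(E)$. For a family of
regular functions, the spaces $L(F)$ form a locally trivial family. We write
$\oplus$ for the sum of functions of separate variables.

A {\em generating function} of $\Phi\in\Cont$ is a conical function
$P(u,u';\eta)$, with base variables $u,u'\in\R^n$ and fibre variable $\eta$,
with the following property. Whenever $\partial_\eta P=0$, the points
\[ z=(u,-\partial_uP)\quad\mbox{and}\quad z'=(u',\partial_{u'}P) \]
satisfy $z'=\Phi(z)$, and $z=0$ implies $\eta=0$. If $P$ and $Q$ generate
$\Phi$ and $\Psi$, then
\[ (P\# Q)(u,u'';u',\eta,\eta')=P(u,u';\eta)+Q(u',u'';\eta') \]
generates $\Psi\Phi$, and $\overline{P}(u,u';\eta)=-P(u',u;\eta)$
generates~$\Phi^{-1}$. We also put $(\tr P)(u,\eta)=P(u,u;\eta)$.

A map that is $C^1$-close to the identity has the classical generating
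function $v\cdot(u'-u)-f(u',v)$ with fibre variable $v\in\R^n$, where $f$ is
conical and depends continuously on the map. For the identity this is
\[ O(u,u';v)=v\cdot(u'-u). \]
By subdivision, a contact isotopy starting at the identity has a family of
generating functions starting at a quadratic form. Any member of a family
with this property will be called {\em admissible}. Admissibility is
preserved by $\#$ and by $P\mapsto\overline{P}$.

Call a conical function $T$ a {\em stabilizer} if $T\oplus(-T)$ is homotopic
to a quadratic form through regular functions. Then $T$ is regular and its
gradient has degree~$\pm1$. Sums and negatives of stabilizers are
stabilizers, and $P\oplus T$ generates the same map as~$P$. (Stabilization
by non-quadratic functions also appears in~\cite{acgk}.)

\begin{lem}
\label{lem:path}
Let $\Phi_t$, $0\leq t\leq 1$, be an isotopy in $\Cont_0$, and let $P,Q$ be
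admissible generating functions of $\Phi_0,\Phi_1$. Then there are
stabilizers $T,T'$ such that, up to the order of the fibre variables,
$P\oplus T$ is joined to $Q\oplus T'$ by a family of generating functions of
a reparametrization of~$\Phi_t$.
\end{lem}

\pf{Proof}
Write $P\sim Q$ if the conclusion holds for a constant isotopy. This is an
equivalence relation. We first show that $U\# P\sim P$ if $U$ is admissible
and generates the identity. Consider
\[ U(tu,tu+w;\eta)+P(u+tw,u'';\eta'),\qquad 0\leq t\leq 1, \]
with fibre variables $w,\eta,\eta'$. At a fibrewise critical point we have
$w=0$ and $-\partial_1U=\partial_2U=-t\partial_1P$. Hence all these functions
generate the same map as~$P$. For $t=1$ we get $U\# P$ after the shear
$u'=u+w$, and this shear can be deformed to the identity. For $t=0$ we get
$P\oplus T$, where $T(w,\eta)=U(0,w;\eta)$.

To see that $T$ is a stabilizer, take $P=\overline{U}$. If $U_t$ is the
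family that makes $U$ admissible, then $U_t\#\overline{U}_t$ generates the
identity for all~$t$. So $\overline{U}\oplus T$ is homotopic to a quadratic
form through generating functions of the identity. Setting the second base
variable equal to zero turns any such function into a regular one, and it
turns $\overline{U}\oplus T$ into $(-T)\oplus T$.

Applying bars gives $P\# U\sim P$ as well. So admissible generating
functions $P,Q$ of the same map satisfy
$P\sim P\#\overline{Q}\# Q\sim Q$. In general, choose an admissible family
$U_t$ for $\Phi_t\Phi_0^{-1}$ and note that $P\sim P\# U_0$ and
$P\# U_1\sim Q$.
\epf

We shall not assume that our group acts by elements of~$\Cont_0$. The
following well-known fact (cf.~\cite{casp16}) takes care of this. Identify
the complement of a point in the sphere with the standard contact
$\R^{2n-1}$, and let $\Cont_c$ be its group of compactly supported
contactomorphisms.

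\begin{lem}
\label{lem:pi0}
The map $\pi_0(\Cont_c)\rightarrow\pi_0(\Cont)$ is an isomorphism of abelian
groups.
\end{lem}

\pf{Proof}
By the contact disc theorem with parameters (cf.~\cite[2.6.7]{geig08}), the
space of Darboux balls in the sphere is weakly equivalent to the unitary
frame bundle of~$\xst$. On this bundle the subgroup $\U(n)\subset\Cont$ acts
simply transitively. The homotopy sequence for the restriction to a ball now
gives the isomorphism. Any two classes have representatives with disjoint
supports, so they commute.
\epf

\section{Groups of order $3p$}
Groups of order $6$ and $9$ are covered by the classical conditions. So
suppose that $G=D_{p,3}$ acts freely on $(S^{2n-1},\xst)$. Being of odd
order, $G$ lies in~$\Cont$. By Lemma~\ref{lem:pi0}, the element
$x\in[G,G]$ lies in~$\Cont_0$. Put $a=y$ and $b=yx$. Then
\[ a^3=b^3=(ba)^3=1,\qquad aba=a^{-1}xa=x^l, \]
where $l$ is a positive integer with $1+l+l^2\equiv 0$ mod~$p$.

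Consider the torus with vertices $i\in\Z/3$, with edges $\alpha_i$ and
$\beta_i$ from $i$ to $i+1$, and with the three faces
\[ \alpha_0\alpha_1\alpha_2,\qquad \beta_0\beta_1\beta_2,\qquad
\alpha_0\beta_1\alpha_2\beta_0\alpha_1\beta_2 .\]
A {\em labelling} assigns an element $\Phi_e\in\Cont$ to each edge~$e$. We
list the labels in the order
$\alpha_0,\alpha_1,\alpha_2,\beta_0,\beta_1,\beta_2$. The labelling is
{\em flat} if the composition around each face is the identity, and
{\em free} if none of the three maps
$\Phi_{\alpha_{i+2}}\Phi_{\beta_{i+1}}\Phi_{\alpha_i}$ has a fixed point on
the sphere. Both properties are preserved by {\em gauge transformations},
which replace the label of each edge from $i$ to $i+1$ by
$\gamma_{i+1}^{-1}\Phi_e\gamma_i$ for given $\gamma_i\in\Cont$. The labelling
\[ \Lambda_0=(a,a,a,b,b,b) \]
is flat and free. The gauge transformation $\gamma_i=a^i$ takes it to
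\[ \Lambda_1=(\id,\id,\id,x,x^l,x^{-l-1}). \]

Suppose the labels have generating functions~$P_e$. Let $A_i$ and $B_i$
denote $O\# P_e\# O$ for $e=\alpha_i$ and $e=\beta_i$, respectively, and set
\begin{align*}
F={}&\tr(A_0\# A_1\# A_2)\oplus\tr(B_0\# B_1\# B_2)\\
&\oplus\bigl(-\tr(A_0\# B_1\# A_2\# B_0\# A_1\# B_2)\bigr).
\end{align*}
The domain $E$ of $F$ has one variable in $\R^n$ for each of the twelve
corners of the faces, and two copies of the fibre variables of each $A_i$
and~$B_i$. Let $\Delta\subset E$ be the subspace on which these two copies
agree, and on which the four corner variables at each vertex agree. Then
\begin{equation}
\label{eq:dim}
F|_\Delta=0\qquad\mbox{and}\qquad \dim E=2\dim\Delta+6n.
\end{equation}

For a flat labelling $F$ need not be regular, so we perturb it. The factors
$O$ just inserted contribute $24$ terms $\pm O(u,u';v)$ to~$F$. Call
$z_k=(u',v)\in\R^{2n}$ the {\em marker} of the $k$th of these terms. The
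eight markers at the vertex $i$ form a vector~$Z_i$. On $\Delta$ this vector
lies in the subspace $D$ on which the two markers of each half-edge agree.
Choose a smooth function $\chi:(\R^{2n})^8\setminus0\rightarrow[0,1]$,
homogeneous of degree zero, such that $\chi(Z)=1$ whenever
${\rm dist}(Z,D)\geq\kappa|Z|$. For real weights $c_k$ put
\[ \rho=\sum_i\chi(Z_i)\sum_{z_k\in Z_i}c_k|z_k|^2 .\]
If $\chi$ vanishes near $D$ we call it a {\em cut-off}, and then
$\rho|_\Delta=0$.

A critical point of $F+\rho$ determines a closed trajectory in $\R^{2n}$
around each face. Along an edge the trajectory moves by~$\Phi_e$. At the
$k$th inserted term it {\em jumps} from $(u,v)$ to
\[ (u,v)\pm(-\partial_v\rho,\partial_{u'}\rho), \]
where the sign is that of the face in~$F$. If all three trajectories are
zero, so is the critical point. If $Z_i=0$, or if $\chi=1$ near $Z_i$, the
jumps at the vertex $i$ are the linear symplectic maps $R_{\pm c_k}$, where
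\[ R_c(u,v)=\bigl(u-2cv,\ v+2c(u-2cv)\bigr). \]
To first order in $c$ this is a Reeb flow. For small $c\neq0$ it has no fixed
point on the sphere. The composition of the $\Phi_e$ and the $R_{\pm c_k}$
around a face will be called the {\em return map} of that face.

\begin{lem}
\label{lem:critical}
Let $\cal K$ be a compact set of free labellings. Let $\kappa$ be small, and
let $|c_k|\leq\varepsilon$, with $\varepsilon$ small in terms of $\cal K$ and
the $C^1$-norm of~$\chi$. Then, for all labellings in a $C^0$-neighbourhood
of $\cal K$ and all generating functions, every jump at a critical point of
$F+\rho$ is given by~$R_{\pm c_k}$. In particular, $F+\rho$ is regular if no
return map has a fixed point on the sphere.
\end{lem}

For $\chi\equiv1$ the conclusion holds for every labelling.

\pf{Proof}
The jumps at $i$ have size at most $C\varepsilon|Z_i|$, where $C$ depends
on~$\chi$. So the two markers at a corner differ by at most
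$2C\varepsilon|Z_i|$. Call $i$ exceptional if $Z_i\neq0$ and
${\rm dist}(Z_i,D)\leq\kappa|Z_i|$. The link of a vertex is a single cycle of
corners and half-edges. Hence at an exceptional vertex all eight markers
agree up to a fixed multiple of $(\kappa+C\varepsilon)|Z_i|$, and each has
norm at least $|Z_i|/4$.

It follows that every jump, at any vertex, is small relative to the point
that jumps. So a non-zero trajectory projects to a trajectory on the sphere
with small jumps. If $i$ were exceptional, the trajectory around the hexagon
would be non-zero, and its projection would nearly close up after the edges
$\alpha_i\beta_{i+1}\alpha_{i+2}$. This is impossible near a compact set of
free labellings.
\epf

Say that the weights are {\em simple} if in each face one weight equals
$\varepsilon>0$ and the others vanish. For a flat labelling the return maps
are then conjugate to~$R_{\pm\varepsilon}$.

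The next lemma is the main computation. Let $X(u,u';\eta)$ be an admissible
generating function of~$x$. We equip $\Lambda_1$ with the generating
functions
\begin{equation}
\label{eq:model}
O,\quad O,\quad O,\quad X,\quad X^{\# l},\quad \overline{X}^{\#(l+1)},
\end{equation}
each with an arbitrary stabilizer added.

\begin{lem}
\label{lem:model}
For these generating functions, a cut-off $\chi$ and simple weights, all as
in Lemma~{\rm\ref{lem:critical}}, the inclusions
$S(\Delta)\rightarrow L(\pm F+\rho)$ induce isomorphisms in homology.
\end{lem}

\pf{Proof}
The two signs are treated alike, so consider $F+\rho$. This function is
regular. The stabilizers contribute a direct summand
$T(\theta)-T(\theta')$, with $T$ a stabilizer. First deform $\chi$ linearly
to~$1$. Next deform $X$ to a quadratic form, which keeps the labelling flat.
Finally deform $T\oplus(-T)$ to a quadratic form. All functions in this
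homotopy are regular, so $L(F+\rho)$ has the homotopy type of a sphere.

We now find a sphere that links $S(\Delta)$ once. If the factors $O$ are
ignored, the word around the first face is empty, and the word around each
of the other two is $X^{\#(l+1)}\#\overline{X}^{\#(l+1)}$. Let
$\Delta'\subset E$ be defined by the following equations:
\begin{itemize}
\item $u=u'$ in every term $O(u,u';v)$;
\item in each face, the $j$th factor $X$ from the left and the $j$th factor
$\overline{X}$ from the right have matching arguments, so that they cancel;
\item $\theta=\theta'$.
\end{itemize}
Then $F|_{\Delta'}=0$. A face with $m$ factors $O$ and $s$ cancelling pairs
contributes $2(mn+sn+s\dim\eta)$ to $\dim E$, and $mn+(s+1)n+s\dim\eta$ to
$\dim\Delta'$. With~(\ref{eq:dim}) this gives
$\dim\Delta+\dim\Delta'=\dim E$. So $\Delta_0=\Delta\cap\Delta'$ and
$(\Delta+\Delta')^\perp$ have the same dimension. We claim that
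\begin{equation}
\label{eq:excess}
\nabla F:\ \Delta_0\setminus0\longrightarrow(\Delta+\Delta')^\perp\setminus0
\end{equation}
has degree~$\pm1$.

The $l+1$ factors $X$ occur in the order $\beta_0\beta_1$ in one face and in
the order $\beta_1\beta_0$ in the other. The two matchings with the factors
of $\beta_2$ therefore differ by a cyclic shift by one place. So on
$\Delta_0$ all factors $X$ have the same arguments, and all base variables
have a common value~$u$. Thus $\Delta_0$ has coordinates $u,\eta,\theta$ and
one $v_j$ for each factor $O$ on an edge.

Put $v_-=-\partial_1X$ and $v_+=\partial_2X$, evaluated at $(u,u;\eta)$. At a
point of $\Delta_0$, the non-zero components of $\nabla F$ are
$\pm\partial_\eta X$, $\pm\nabla T$, and the differences of those vectors
$v_j,v_\pm$ that are adjacent in a face. As the graph is connected, these
differences determine all others. Hence $\nabla F$ is the composition of the
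map
\[ (v_j,u,\eta,\theta)\longmapsto
\bigl(v_j-v_-,\ \nabla(\tr X)(u,\eta),\ \nabla T(\theta)\bigr) \]
with a linear injection. It is enough to show that $\nabla(\tr X)$ has degree
$\pm1$. For then the displayed map has degree $\pm1$ and is onto, so the
injection is an isomorphism onto $(\Delta+\Delta')^\perp$.

With $z,z'$ as in the definition of a generating function, consider
\[ (u,u',\eta)\longmapsto(\partial_\eta X,\ z-tz'),\qquad 0\leq t\leq1 .\]
These maps vanish only at the origin, because $x$ has no fixed point on the
sphere. For $t=1$ the degree is that of $\nabla(\tr X)$, up to sign. For
$t=0$, deforming $X$ to a quadratic form gives a homotopy to a linear
isomorphism. This proves the claim.

On $\Delta\setminus0$ we have $\nabla(F+\rho)=\nabla F\neq0$. So for small
$\delta>0$ the map $w\mapsto w-\delta\nabla F(w)$ pushes $\Delta\setminus0$
into the cone $\{F+\rho<0\}$, which is disjoint from~$\Delta'$. Compose it
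with the projection to
\[ E/\Delta'\cong\Delta/\Delta_0\oplus(\Delta+\Delta')^\perp .\]
Dividing the second component by $-\delta$ and letting $\delta$ tend to zero,
we obtain the map $w\mapsto([w],{\rm pr}\,\nabla F(w))$. Up to sign, this has
the degree of~(\ref{eq:excess}). So the inclusion of $S(\Delta)$ in the
homotopy sphere $L(F+\rho)$ is split injective in homology, and the lemma
follows.
\epf

The group $\Z/3$ acts on the torus by shifting indices. If the labels,
generating functions and weights are invariant under this shift, then $F$
and $\rho$ are invariant under the corresponding permutation of the
variables. Let $E^*\subset E$ be the fixed subspace.

\begin{prop}
\label{prop:symmetric}
There are shift invariant choices of labelling, generating functions and
$\rho$, with $\rho|_\Delta=0$, such that
\begin{itemize}
\item[{\rm(a)}] the functions $\pm F+\rho$ are regular, and the inclusions
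$S(\Delta)\rightarrow L(\pm F+\rho)$ induce isomorphisms in homology;
\item[{\rm(b)}] the restriction of $F+t\rho$ to $E^*$ is regular for
$|t|\leq1$.
\end{itemize}
\end{prop}

\pf{Proof}
Choose a cut-off and $\varepsilon$ as in Lemma~\ref{lem:critical} for
${\cal K}=\{\Lambda_0\}$. Consider weights in $[0,\varepsilon]$ whose maximum
in each face is~$\varepsilon$. A return map of $\Lambda_0$ is a product of
conjugates of the $R_{\pm c_k}$ by elements of~$G$. It therefore moves points
of the sphere by $\sum c_kY_k$, up to an error of order $\varepsilon^2$,
where the vector fields $Y_k$ are transverse to $\xst$ and all point to the
same side. For small $\varepsilon$ it has no fixed point, and the same holds
for the negatives of these weights. We fix such an $\varepsilon$, which we
also take small compared with the displacement of points by the non-trivial
elements of~$G$. The return maps then remain fixed point free for all
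labellings in a small $C^0$-neighbourhood $\cal N$ of~$\Lambda_0$.

By Lemma~\ref{lem:pi0} there is a $\phi\in\Cont_c$ in the common isotopy
class of $a$ and $b$, and there is an isotopy in $\Cont_c$ from $\phi^3$ to
the identity. Conjugating by a dilation, we can move their supports into an
arbitrarily small ball about the origin of $\R^{2n-1}$. Fix another
representative $\phi'$ of the class of $a$, supported away from the origin.
For $g=a,b$, fix an isotopy $\psi_t$ from the identity to $(\phi')^{-1}g$.
Then $\psi_t^{-1}\phi\psi_t$ is an isotopy from $\phi$ to $g^{-1}\phi g$, and
it is $C^0$-small if the ball is small. Consequently $g\phi^{-1}\in\Cont_0$
is joined to each of
\[ \phi^{-1}g,\qquad\phi^{-2}g\phi,\qquad g\phi^2 \]
by an isotopy that stays $C^0$-close to~$g$.

Our invariant labelling is obtained from $\Lambda_0$ by replacing $g$ with
$g\phi^{-1}$, and all weights are~$\varepsilon$. We deform these data in
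three steps.
\begin{itemize}
\item[(1)] Deform the weights linearly to simple ones.
\item[(2)] Use the isotopies above to move the labelling, within $\cal N$, to
the gauge transform of $\Lambda_0$ by
$(\gamma_0,\gamma_1,\gamma_2)=(\id,\phi,\phi^2)$.
\item[(3)] Move $\gamma_i$ by an isotopy from $\phi^i$ to $a^i$. This is a
path of flat and free labellings ending at~$\Lambda_1$.
\end{itemize}
After step (2) the return maps are conjugate to $R_{\pm\varepsilon}$. So
before step (3) we may decrease $\varepsilon$, and then pass linearly to a
cut-off with smaller $\kappa$, in order that Lemma~\ref{lem:critical} applies
to the path in~(3).

All labels in this deformation lie in $\Cont_0$. By Lemma~\ref{lem:path}, it
is covered by a family of generating functions which leads, after
stabilization, from shift invariant admissible ones to those
in~(\ref{eq:model}). Adding further stabilizers, we may assume that at the
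start all six edges carry the same stabilizer. By Lemma~\ref{lem:critical},
the functions $\pm F+\rho$ are regular throughout, and they vanish
on~$\Delta$. So (a) follows from Lemma~\ref{lem:model}.

A critical point of $(F+t\rho)|_{E^*}$ is an invariant critical point of
$F+t\rho$. If it is non-zero, Lemma~\ref{lem:critical} shows that it yields a
fixed point on the sphere of a map that is $C^0$-close to $a$, $b$ or~$ba$.
As $G$ acts freely, this proves~(b).
\epf

\pf{Proof of Theorem~{\rm\ref{thm:3p}}}
Take $F$ and $\rho$ from the proposition, and let $F^*=F|_{E^*}$. The shift
permutes the variables freely. So with $d=\dim(\Delta\cap E^*)$,
equation~(\ref{eq:dim}) gives
\[ \dim E^*=2d+2n .\]
By Smith theory, if a compact $\Z/3$-pair has trivial cohomology mod~$3$,
then so has the pair of fixed point sets~\cite[III.7.9]{bred72}. By (a) and
(b), both $L(F^*)$ and $L(-F^*)$ therefore have the mod~$3$ cohomology
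of~$S^{d-1}$. These two manifolds cover $S(E^*)$ and meet along their common
boundary. Alexander duality gives $\dim E^*=2d$, a contradiction.
\epf

\section{Separating data and a reduction theorem}
From now on $G=D_{p,q}$ with $q$ odd, $N=\langle x\rangle$ and
$H=\langle y\rangle$. Let $V$ be a unitary representation of $G$ with
$V^N=0$. The non-trivial isotropy groups on $S(V)$ are the conjugates of
$H$, and $\dim V^H=(\dim V)/q$. Let $I\subset V$ be an $H$-invariant
isotropic real subspace with $I^H=0$, and let $K$ be its symplectic
orthogonal. Then $K$ is coisotropic and contains~$V^H$. Our aim is to move
$S(K)$ off its translates, and the following linear data allow us to do so.

\begin{defn}
Let $g\in N$, $g\neq1$. A {\em separating datum} for $g$ consists of $V$ and
$I$ as above, a vector $e\in I\cap gI$, and a real linear $H$-map
$\pi:V\rightarrow Y$ to an orthogonal representation of $H$, with
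$\pi(e)\neq0$. The subspace $P=\pi(K\cap gK)$ is required to satisfy
$P\cap hP=0$ for $1\neq h\in H$, and one of the following must hold:
\begin{itemize}
\item[{\rm(i)}] $\pi(g^{-1}e)=0$;
\item[{\rm(ii)}] $\pi$ is the identity of $V$, and $hP\cap g^{-1}K=0$ for all
$h\in H$.
\end{itemize}
\end{defn}

\begin{thm}
\label{thm:reduction}
If every non-trivial element of $N$ has a separating datum, then $G$ acts
freely by contactomorphisms on $(S^{2n-1},\xst)$ for infinitely many~$n$.
\end{thm}

This will be proved in Section~6. Theorem~\ref{thm:pq} follows from it and
the two propositions of the next section.

\section{Groups of order $pq$}
Let $\Omega\subset\F_p^\times$ be the subgroup of order $q$, and let $\zeta$
be a primitive $p$th root of unity. For $a\in\F_p^\times$ let $W_a$ be the
space of complex functions on $\Omega$, with the action
\[ (xw)(t)=\zeta^{at}w(t),\qquad (yw)(t)=w(rt). \]
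The mean value of the product identifies $W_a^*$ with~$W_{-a}$. Embed the
field of $pq$th roots of unity in ${\mathbb Q}_p(\zeta)$, and let $\tau$ be
the character of $\Omega$ whose values are the $p$-adic integers
$\tau(t)\equiv t$ mod~$p$. The powers of $\tau$ form a basis of eigenvectors
for $H$ in each~$W_a$.

If $U$ is a sum of spaces $W_a$, we give $V=U\oplus U^*$ the real part of its
canonical symplectic form. An invariant compatible complex structure makes
$V$ a unitary representation. We shall take $I=J\oplus J'$, where
$J\subset U$ and $J'\subset U^*$ are complex $H$-invariant subspaces without
fixed vectors that annihilate each other.

The first lemma is a relative of Chebotar\"ev's theorem on the minors of the
Fourier matrix, and is proved in a similar way (cf.~\cite{stle96}).

\begin{lem}
\label{lem:span}
Let $J\subset W_a$ be spanned by $\ell\geq q/3$ consecutive powers of~$\tau$.
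Then the translates of $J$ under any three distinct elements of $N$
span~$W_a$.
\end{lem}

\pf{Proof}
Otherwise there are $\mu_t\in{\mathbb Q}_p(\zeta)$, not all zero, such that
\begin{equation}
\label{eq:moments}
\sum_{t\in\Omega}\mu_t\tau(t)^b\zeta^{jt}=0
\end{equation}
for $0\leq b<\ell$ and three integers $j$ that are distinct mod~$p$. Put
$\varpi=\zeta-1$ and $m_s=\varpi^s\sum_t\mu_t\tau(t)^s$ for $0\leq s<q$.
Scale the $\mu_t$ so that the $m_s$ are integral and not all divisible
by~$\varpi$. By Fourier inversion, the numbers $\varpi^{q-1}\mu_t$ are then
integral. Multiply (\ref{eq:moments}) by $\varpi^b$ and substitute
\[ \zeta^{jt}=(1+\varpi)^{j\tau(t)}=\sum_{s\geq0}\binom{j\tau(t)}{s}\varpi^s .\]
The terms with $b+s\geq q$ vanish mod~$\varpi$. Each of the others is
congruent to $m_{b+s}j^s/s!$. So the $b$th derivative of the polynomial
$\sum_{s<q}m_sT^s/s!$ vanishes mod~$\varpi$ at $T=j$. Mod~$\varpi$ this is a
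non-zero polynomial of degree less than $q<p$. It cannot have three zeros of
order at least $\ell\geq q/3$.
\epf

\begin{prop}
If $q\geq11$, every non-trivial $g\in N$ has a separating datum.
\end{prop}

\pf{Proof}
Take $U=W_1$. Let $J\subset W_1$ be spanned by $\tau,\ldots,\tau^{(q+1)/2}$,
and $J'\subset W_{-1}$ by $\tau,\ldots,\tau^{(q-3)/2}$. These subspaces
annihilate each other. Since $2\dim J>q$, there is a non-zero
$e\in J\cap gJ$. Since $(q-3)/2\geq q/3$, the lemma shows that any three
translates of $I$ by distinct elements of $N$ span~$V$. So the corresponding
translates of $K$ intersect in zero. The elements $1$, $g^{-1}$ and
$hgh^{-1}$, for $h\in H$, are all distinct because $q$ is odd. Hence we have
a datum of type~(ii).
\epf

\begin{prop}
If $q\geq5$ and $p>8^{q-1}$, every non-trivial $g\in N$ has a separating
datum.
\end{prop}

\pf{Proof}
Let $U$ be the sum of all the $W_a$. On each summand, $g$ is multiplication
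by a function $z=\sum_kz_k\tau^k$, and $z$ runs through all the functions
$t\mapsto\zeta^{at}$ with $a\neq0$. Define $f_\pm\in U^*$ on each summand by
\[ f_+=z_1\tau,\qquad f_-=-z_{-1}\tau^{-1}, \]
and put $f=f_++f_-$. Then $g^{-1}f=zf$ has mean value zero on each summand.
So the complex span $J'$ of its $H$-orbit has no fixed vectors. We claim
that there is an $e\in U$ with $f_+(e)\neq0$ such that
\begin{itemize}
\item all components of $e$ and of $g^{-1}e$ have mean value zero;
\item $J'$ annihilates $e$ and $g^{-1}e$;
\item $f_+(g^{-1}e)=f_-(g^{-1}e)=0$.
\end{itemize}
Given such an $e$, let $J$ be spanned by the $H$-orbits of $e$ and $g^{-1}e$.
Let $\pi$ be the projection to $U$ followed by $(f_+,f_-):U\rightarrow\C^2$.
As $f\in gJ'$, the space $P$ lies in the line $w_++w_-=0$. The group $H$ acts
on $\C^2$ by two distinct characters, so the translates of this line are
distinct. We thus have a datum of type~(i).

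Suppose the claim is false. Then $f_+$ is a linear combination of the linear
conditions listed above. After multiplication by $z$, this says that there
are $A,B\in\C[H]$ and $c_\pm\in\C$, the same for all summands, such that
\[ R(z)=zf_++B(zf)+zA(zf)+c_+f_++c_-f_- \]
lies in the span of $1$ and~$z$. The coordinates of $1\wedge z\wedge R(z)$
are polynomials of degree at most four in the values $z(t)$, and they vanish
for $z(t)=\zeta^{at}$, $a=1,\ldots,p-1$.

A monomial $\prod z(t)^{n_t}$ takes the value $\zeta^{a\sum n_tt}$ there. For
distinct monomials of degree at most four, the sums $\sum n_tt$ are distinct
mod~$p$. Indeed, the difference $d_t$ of the exponents is not constant, as
$q\geq5$. So $\sum d_t\tau(t)$ is a non-zero integer of the $q$th cyclotomic
field, of norm at most $8^{q-1}<p$. There are fewer than $p$ such monomials.
By Vandermonde's determinant, our polynomials vanish identically.

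Taking the homogeneous part of degree three, we find that $zf_++B(zf)$ lies
in the span of $1$ and $z$ for every non-constant function $z$ on~$\Omega$.
Write $B\tau^k=B_k\tau^k$. For $z=\tau+\tau^{-1}$ and for
$z=\tau^{-1}+\tau^3$, this expression equals
\[ 1+(1+B_2)\tau^2-B_{-2}\tau^{-2}\qquad\mbox{and}\qquad
-B_2\tau^2-B_{-2}\tau^{-2}, \]
respectively. Since $q\geq5$, the character $\tau^2$ differs from all the
others that occur here. So $B_2=-1$ and $B_2=0$, a contradiction.
\epf

\section{Proof of the reduction theorem}
We begin with the removal of the fixed points of~$H$. Let $V$, $I\neq0$ and
$K$ be as in Section~4.

\begin{lem}
\label{lem:twist}
There is an integer $m_0>0$, depending only on the $H$-module $I$, with the
following property. If $m_0$ divides $m=\dim_\C V^H$, then for every
neighbourhood $\cal U$ of $S(K)$ there is a free contact action of $H$ on
$S(V)$ that agrees with the linear action outside a compact subset
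of~$\cal U$.
\end{lem}

\pf{Proof}
Put $M=iI$. As a representation of $H$ we have
$V=T^*M\oplus V^H\oplus V'$, with coordinates $(u,v,w,w')$ in which
$K=\{u=0\}$. Let $\lambda$ be a primitive $q$th root of unity. Let $y'$ be
the unitary map that is multiplication by $\lambda$ on $V^H$ and equals $y$
on the other summands. It generates a free action on~$S(V)$.

We need a null-homotopic smooth map $\gamma:S(M)\rightarrow\U(m)$ with
$\gamma(yu)=\lambda\gamma(u)$. The flat line bundle with holonomy $\lambda$
over the lens space $S(M)/H$ has finite order in reduced $K$-theory. So the
sum of $k$ copies of it is trivial for some $k$, which gives a map to $\U(k)$
with the required equivariance. The homotopy class of the sum of $q$ copies
of this map is divisible by~$q$. An equivariant modification on an orbit of
$q$ small discs changes the class by an arbitrary multiple of $q$, so we can
make it zero. Thus $\gamma$ exists for $m_0=qk$ and, by taking sums, for its
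multiples.

Extend $\gamma$ to $M\setminus0$ as a function of $u/|u|$. Under
$(u,w)\mapsto\gamma(u)w$, the radial Liouville form on $V^H$ pulls back to
itself plus a term $\vartheta(u,w)\cdot du$. Here $\vartheta$ is quadratic in
$w$ and homogeneous of degree $-1$ in~$u$. With the Liouville form
$v\cdot du$ on $T^*M$, it follows that
\[ \Phi(u,v,w,w')=\bigl(u,\ v-\vartheta(u,w),\ \gamma(u)w,\ w'\bigr) \]
is a symplectomorphism of $V\setminus K$ commuting with positive scalars. It
satisfies $\Phi y=y'\Phi$.

The same formula, applied to a null-homotopy of $\gamma$, gives a contact
isotopy of $S(V)\setminus S(K)$ from the identity to~$\Phi$. Let
$C\subset S(V)\setminus S(K)$ be a compact $H$-invariant neighbourhood of
$S(V)\setminus{\cal U}$. Cutting off the contact Hamiltonian of the isotopy,
we obtain a contactomorphism $\Psi$ of $S(V)$ that equals $\Phi$ on~$C$. Then
$\Psi^{-1}y'\Psi$ generates a free action and equals $y$ on~$C$.
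\epf

Let $\Sigma=S(W_1\oplus\C)$, where $x$ acts trivially on $\C$ and $y$ acts
by~$\lambda$. This sphere has no $G$-fixed point. The next lemma rests on an
idea of Conner and Floyd~\cite{cofl59}; see also~\cite{bart92}.

\begin{lem}
\label{lem:map}
For every $V$ with $V^N=0$ there is a smooth $G$-map $S(V)\rightarrow\Sigma$.
\end{lem}

\pf{Proof}
Raise the coordinates of $W_1$ to a positive power that is $1$ mod $p$ and
$0$ mod $q$, and the last coordinate to a positive power that is $0$ mod $p$
and $1$ mod~$q$. This gives a $G$-map of $\Sigma$ to itself of degree
divisible by~$pq$. Modifying it near a free orbit, we get a $G$-map $\psi$ of
degree zero.

Now send $S(V^H)$ to an $H$-fixed point of~$\Sigma$. This defines a $G$-map
on the singular set of $S(V)$, which is the disjoint union of the translates
of $S(V^H)$. The remaining cells are free. Any $G$-map on a skeleton extends
over the next skeleton after composition with the null-homotopic map~$\psi$.
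Finally we smooth the map equivariantly.
\epf

\begin{prop}
\label{prop:disjoint}
Suppose every non-trivial element of $N$ has a separating datum. Then there
is a pair $(V_1,I)$ as in Section~$4$ with the following property. For every
$V=V_1\oplus V_0$ with $V_0^N=0$ there is an $H$-equivariant contactomorphism
$\varphi$ of $S(V)$ such that the $p$ translates of $\varphi(S(K))$ under $N$
are pairwise disjoint. Here $K$ is the symplectic orthogonal of $I$ in~$V$.
\end{prop}

\pf{Proof}
We shall find an $H$-invariant conical function $\mu$ on $V$ with the
following property.
\begin{itemize}
\item[$(*)$] For each $1\neq g\in N$ and each $v\in S(K\cap gK)$ there is an
$e\in I\cap gI$ with $d(\mu-\mu\circ g^{-1})_v(e)>0$.
\end{itemize}
This condition is $C^1$-open, so $\mu$ may then be taken smooth away from the
origin. Let $\varphi_t$ be its Hamiltonian flow. We claim that
$\varphi=\varphi_t$ will do for small $t>0$. If not, then for some $g\neq1$
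we have
\[ \varphi_t(v_t)=g\varphi_tg^{-1}(v'_t),\qquad v_t\in S(K),\quad v'_t\in gK, \]
along a sequence $t\rightarrow0$. We may assume that $v_t$ and $v_t'$
converge to some $v\in S(K\cap gK)$. For $e\in I\cap gI$, the symplectic
pairing with $e$ vanishes on $K$ and on~$gK$. Apply it to both sides, divide
by $t$ and pass to the limit. This gives $d(\mu-\mu\circ g^{-1})_v(e)=0$,
contrary to~$(*)$.

{\em Choice of $V_1$.} Consider a separating datum for $g$ and a point
$w\in\Sigma$ not fixed by~$H$. There is a smooth $H$-map
$c:\Sigma\rightarrow Y$ with
\begin{equation}
\label{eq:c}
\langle c(w),\pi e\rangle>\langle c(g^{-1}w),\pi g^{-1}e\rangle .
\end{equation}
Indeed, take $c$ supported near the orbit~$Hw$. If $g^{-1}w\notin Hw$, put
$c(w)=\pi e$. If $g^{-1}w=hw$, put $c(w)=\pi e-h^{-1}\pi g^{-1}e$, which is
non-zero by (i) or~(ii).

The points $w$ and $g^{-1}w$ are never both fixed by $H$, since $G$ has no
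fixed point on~$\Sigma$. By compactness we obtain finitely many elements
$g_s$, separating data $(V_s,I_s,e_s,\pi_s)$ and maps $c_s$, with $s$ in an
index set $\cal S$, such that the following holds. For all $g\neq1$ and
$w\in\Sigma$, either (\ref{eq:c}) holds at $w$ for some $s$ with $g_s=g$, or
it holds at $g^{-1}w$ for some $s$ with $g_s=g^{-1}$. Let $(V_1,I)$ be the
direct sum of these data, and regard each $\pi_s$ as a map on~$V$. For given
$g$, the {\em test vectors} are the $e_s$ with $g_s=g$ and the $-ge_s$ with
$g_s=g^{-1}$. They lie in $I\cap gI$. If we put
\[ (\delta_s\mu)(v)=d\mu_v(e_s)-d\mu_{g_s^{-1}v}(g_s^{-1}e_s), \]
then the derivative in $(*)$ along a test vector is $(\delta_s\mu)(v)$ in the
first case and $(\delta_s\mu)(g^{-1}v)$ in the second.

{\em The main term.} For each $s$ choose an $H$-invariant conical function
$\nu_s$ on $Y_s$ that equals $|w|\langle w,\pi_se_s\rangle$ near
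$P_s\setminus0$. In case (ii) we also require that it vanish near
$g_s^{-1}K_s\setminus0$. This is possible by the definition of a separating
datum. On $P_s\setminus0$ we have $d\nu_s(\pi_se_s)>0$. Put
$\mu_1=\sum_s\nu_s\circ\pi_s$. Only the $s$th summand contributes to
$\delta_s\mu_1$. On $K\cap g_sK$ the second term of $\delta_s\mu_1$ vanishes,
by (i) or~(ii). So there we have
\[ (\delta_s\mu_1)(v)\geq0,\qquad\mbox{with equality only if }\pi_sv=0 .\]

{\em The correction.} Let $f:S(V)\rightarrow\Sigma$ be the map of
Lemma~\ref{lem:map}, and let $\beta$ be a compactly supported smooth function
on $\R$ that equals $1$ near~$0$. For small $\eta>0$ define an $H$-invariant
conical function by
\[ \mu_2(v)=\sum_s\beta(|\pi_sv|/\eta)\,\langle c_s(f(v)),\pi_sv\rangle ,
\qquad v\in S(V). \]
On $S(V)$, the derivative of the $s$th summand along a fixed vector in
$\ker\pi_s$ is bounded by a multiple of~$\eta$. Let $v\in S(V)$ satisfy
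$\pi_sv=0$. In case (i) we have $g_s^{-1}e_s\in\ker\pi_s$, and in case (ii)
we have $\pi_sg_s^{-1}v=0$. In both cases it follows that
\[ (\delta_s\mu_2)(v)=\langle c_s(f(v)),\pi_se_s\rangle
-\langle c_s(g_s^{-1}f(v)),\pi_sg_s^{-1}e_s\rangle , \]
up to an error bounded by a multiple of~$\eta$.

Fix $\eta$ so small that this error does not affect the
inequalities~(\ref{eq:c}). On $S(K\cap gK)$, the derivatives of
$\mu_1-\mu_1\circ g^{-1}$ along all test vectors are non-negative. At each
point of the compact set where they all vanish, and hence at each point of a
neighbourhood of it, one of the corresponding derivatives of
$\mu_2-\mu_2\circ g^{-1}$ is positive. Outside that neighbourhood, the
largest of the former derivatives is bounded away from zero. So
$\mu=\mu_1+\varepsilon\mu_2$ satisfies $(*)$ for small $\varepsilon>0$.
\epf

\pf{Proof of Theorem~{\rm\ref{thm:reduction}}}
Take $(V_1,I)$ from the proposition. Let $V_0$ be a sum of copies of $W_1$,
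chosen so that $\dim_\C V^H$ is divisible by the number $m_0$ of
Lemma~\ref{lem:twist}. There are infinitely many such choices. Let $\cal U$
be an open $H$-invariant neighbourhood of $\varphi(S(K))$ whose translates
under $N$ are disjoint. It contains $S(V^H)$. By Lemma~\ref{lem:twist},
conjugated by $\varphi$, there is a free contact action $(h,v)\mapsto h*v$ of
$H$ that is linear outside a compact subset of~$\cal U$. In particular it
preserves~$\cal U$.

We keep the linear action of $N$ on $S(V)$, and that of $H$ outside
$N{\cal U}$. On $N{\cal U}$ we let $h\in H$ act by
\[ gv\longmapsto(hgh^{-1})(h*v),\qquad g\in N,\quad v\in{\cal U}. \]
This defines an action of $G$ by contactomorphisms of the standard sphere
$S(V)$. On $N{\cal U}$ it is induced from a free action of $H$, so it is
free. On the complement it is the linear action, which is free there as
well.
\epf

\noindent{\em Remark.}
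The new action of $N$ is linear. That of $H$ differs from $*$ only on the
sets $g{\cal U}$ with $g\neq1$, which $H$ permutes freely. So it is conjugate
to $*$, and hence to a linear action, by a contactomorphism. The actions of
Theorem~\ref{thm:pq} are therefore almost linear in the sense
of~\cite{geth99}.

\vspace{2mm}

We end by returning to dimension five.

\pf{Proof of Corollary~{\rm\ref{cor:five}}}
Unitary maps preserve $\xst$, so one direction is clear. Conversely, let a
finite group $\Gamma$ act freely by contactomorphisms on $S^{2n-1}$, with $n$
a power of~$3$. Its cohomological period divides $2n$, so it contains no
generalized quaternion group and all its Sylow subgroups are
cyclic~\cite[VI.9]{brow82}. Hence
\[ \Gamma=\langle x,y\mid x^m=y^k=1,\ yxy^{-1}=x^r\rangle ,\qquad
\gcd((r-1)k,m)=1 .\]
If $d$ is the order of $r$ mod $m$, the period is $2d$, so $d$ divides~$n$.
Suppose that $d>1$ and that $3$ does not divide $k/d$. Then $y^{k/3}$ acts
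non-trivially on $\langle x\rangle$, and hence on a subgroup of prime order.
This contradicts Theorem~\ref{thm:3p}. So every prime divisor of $d$ divides
$k/d$. By~\cite[Section~5.5]{wolf}, $\Gamma$ then has a fixed point free
unitary representation of degree~$d$. We take $n/d$ copies of it.
\epf

Geiges and Thomas~\cite{geth98} found contact structures on the
$5$-dimensional space forms whose fundamental group is a non-abelian
extension of $\Z/p^k$ by $\Z/3$, with $p\geq5$. Each of these groups contains
$D_{p,3}$. By Theorem~\ref{thm:3p}, every contact structure on one of these
manifolds lifts to a non-standard contact structure on~$S^5$.

\begin{thebibliography}{99}
\bibitem{acgk} M.~Abouzaid, S.~Courte, S.~Guillermou and T.~Kragh, Twisted
generating functions and the nearby Lagrangian conjecture, arXiv:2011.13178.
\bibitem{alla22} S.~Allais, On periodic points of Hamiltonian diffeomorphisms
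of $\C{\rm P}^d$ via generating functions, {\em J. Symplectic Geom.} {\bf 20}
(2022), 1--48.
\bibitem{bart92} T.~Bartsch, On the existence of Borsuk--Ulam theorems,
{\em Topology} {\bf 31} (1992), 533--543.
\bibitem{bem15} M.~S.~Borman, Y.~Eliashberg and E.~Murphy, Existence and
classification of overtwisted contact structures in all dimensions,
{\em Acta Math.} {\bf 215} (2015), 281--361.
\bibitem{bcs14} J.~Bowden, D.~Crowley and A.~I.~Stipsicz, The topology of
Stein fillable manifolds in high dimensions~I, {\em Proc. London Math. Soc.}
{\bf 109} (2014), 1363--1401.
\bibitem{bred72} G.~E.~Bredon, {\em Introduction to Compact Transformation
Groups}, Academic Press, 1972.
\bibitem{brow82} K.~S.~Brown, {\em Cohomology of Groups}, Springer, 1982.
\bibitem{cpp15} R.~Casals, D.~M.~Pancholi and F.~Presas, Almost contact
$5$-manifolds are contact, {\em Ann. of Math.} {\bf 182} (2015), 429--490.
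\bibitem{casp16} R.~Casals and O.~Sp\'a\v{c}il, Chern--Weil theory and the
group of strict contactomorphisms, {\em J. Topol. Anal.} {\bf 8} (2016),
59--87.
\bibitem{chap84} M.~Chaperon, Une id\'ee du type ``g\'eod\'esiques
bris\'ees'' pour les syst\`emes hamiltoniens, {\em C. R. Acad. Sci. Paris}
{\bf 298} (1984), 293--296.
\bibitem{cofl59} P.~E.~Conner and E.~E.~Floyd, On the construction of
periodic maps without fixed points, {\em Proc. Amer. Math. Soc.} {\bf 10}
(1959), 354--360.
\bibitem{geig97} H.~Geiges, Applications of contact surgery, {\em Topology}
{\bf 36} (1997), 1193--1220.
\bibitem{geig08} H.~Geiges, {\em An Introduction to Contact Topology},
Cambridge University Press, 2008.
\bibitem{geth98} H.~Geiges and C.~B.~Thomas, Contact structures and periodic
fundamental groups, arXiv preprint (1998); see also: Contact structures,
equivariant spin bordism, and periodic fundamental groups, {\em Math. Ann.}
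{\bf 320} (2001), 685--708.
\bibitem{geth99} H.~Geiges and C.~B.~Thomas, Almost linear actions by finite
groups on $S^{2n-1}$, {\em Geom. Topol. Monogr.} {\bf 2} (1999), 135--156.
\bibitem{give90} A.~B.~Givental, Nonlinear generalization of the Maslov
index, {\em Adv. Soviet Math.} {\bf 1} (1990), 71--103.
\bibitem{mads78} I.~Madsen, Smooth spherical space forms, in {\em Geometric
Applications of Homotopy Theory~I}, Springer, 1978, 303--352.
\bibitem{mtw76} I.~Madsen, C.~B.~Thomas and C.~T.~C.~Wall, The topological
spherical space form problem~II: existence of free actions, {\em Topology}
{\bf 15} (1976), 375--382.
\bibitem{miln57} J.~Milnor, Groups which act on $S^n$ without fixed points,
{\em Amer. J. Math.} {\bf 79} (1957), 623--630.
\bibitem{mund18} I.~Mundet i Riera, Finite subgroups of Ham and Symp,
arXiv:1605.05494.
\bibitem{petr71} T.~Petrie, Free metacyclic group actions on homotopy
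spheres, {\em Ann. of Math.} {\bf 94} (1971), 108--124.
\bibitem{sand13} S.~Sandon, A Morse estimate for translated points of
contactomorphisms of spheres and projective spaces, {\em Geom. Dedicata}
{\bf 165} (2013), 95--110.
\bibitem{seid15} P.~Seidel, The equivariant pair-of-pants product in fixed
point Floer cohomology, {\em Geom. Funct. Anal.} {\bf 25} (2015), 942--1007.
\bibitem{stle96} P.~Stevenhagen and H.~W.~Lenstra, Chebotar\"ev and his
density theorem, {\em Math. Intelligencer} {\bf 18} (1996), no.~2, 26--37.
\bibitem{ther98} D.~Th\'eret, Rotation numbers of Hamiltonian isotopies in
complex projective spaces, {\em Duke Math. J.} {\bf 94} (1998), 13--27.
\bibitem{wolf} J.~A.~Wolf, {\em Spaces of Constant Curvature}, 6th edition,
AMS Chelsea, 2011.
\end{thebibliography}
\end{document}
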